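\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cl}{{\sf cl}}
\newcommand{\RO}{\mathcal{RO}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}

\begin{document}

\title[De Vries extensions and inductive dimensions]{De Vries extensions and the inductive dimensions of compact Hausdorff spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Filippov showed that a compact Hausdorff space of small inductive dimension $m$ can have large inductive dimension $2m-1$. We prove that for every $n$ with $2\le n\le\infty$ there is a first countable compact Hausdorff space with $\dim=1$, $\ind=2$, and $\Ind=n$. From this we determine all triples $(\dim,\ind,\Ind)$ that occur for compact Hausdorff spaces. The proof first translates the separation of closed sets into a question about a compactification of a countable discrete space, and then answers that question by means of the sensitivity of Boolean functions.
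\end{abstract}

\maketitle

\section{Introduction}

The covering dimension $\dim$, the small inductive dimension $\ind$, and the large inductive dimension $\Ind$ agree on compact metrizable spaces. The problem of finding the relations between them for arbitrary compact Hausdorff spaces goes back to Alexandroff in the 1930s. Three relations are classical (see, e.g., \cite[Ch.~7]{Eng89} and \cite{Eng95}):
\begin{equation}\label{eq: classical}
\dim\le\ind\le\Ind,\qquad \dim=0\Rightarrow\Ind=0,\qquad \ind=1\Rightarrow\Ind=1.
\end{equation}
Lunc \cite{Lun49} and Lokucievski\u{\i} \cite{Lok49} found compact Hausdorff spaces with $\dim<\ind$, and Vop\v{e}nka \cite{Vop58} showed that $\dim=1$ puts no bound on the inductive dimensions. Separating the two inductive dimensions proved to be harder. Filippov constructed a compact Hausdorff space with $\ind=2$ and $\Ind=3$ in \cite{Fil69}, and spaces with $\dim=1$, $\ind=m$, and $\Ind=2m-1$ in \cite{Fil70}. For accounts of these and later examples, and of the problems they leave, see \cite{Eng95,Cha07,Cha19}. To the best of our knowledge the value $2m-1$ has not been exceeded. In particular, it has remained open whether a compact Hausdorff space can have $\ind=2$ and $\Ind=4$, and whether it can have finite $\ind$ and infinite $\Ind$.

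The aim of this article is to show that there are no relations other than (\ref{eq: classical}). In Theorem~\ref{thm: gap} we construct, in ZFC, for each $n$ with $2\le n\le\infty$, a first countable compact Hausdorff space $X_n$ such that
\[
\dim X_n=1,\qquad \ind X_n=2,\qquad \Ind X_n=n.
\]
In Theorem~\ref{thm: triples} we deduce that every triple allowed by (\ref{eq: classical}) is realized by a first countable compact Hausdorff space.

The usual way to raise an inductive dimension is to build, from a space $Y$, a space $Z$ in which every partition between two given closed sets contains a copy of $Y$. For us the difficulty is to do this repeatedly while keeping $\ind Z\le 2$. If $\ind Z\le 2$, then by compactness some partition between the two sets is covered by the one-dimensional boundaries of finitely many small neighborhoods. Thus $Y$ has to be a union of closed one-dimensional sets $Y_1,\dots,Y_N$. We will arrange that the boundary of a basic neighborhood meets each of the relevant copies of $Y$ within a single $Y_j$. We must then force $N$ such boundaries to come together in every partition, although $N$ is large and the covering dimension is only one.

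For this we use a compactification $D\to M$. In the language of Bezhanishvili, Morandi, and Olberding \cite{BMO19}, it is described by its de Vries extension $\RO(M)\to\wp(D)$, which places the regular open sets of $M$, with their proximity, inside a powerset. We take $D$ to be countable and discrete. Then every set of atoms of $\wp(D)$ determines a regular open set, and we can prescribe, atom by atom, regular open sets that are independent as Boolean variables near a common boundary point. We construct $Z$ so that subsets of $D$ give open subsets of $Z$, and partitions of $Z$ give subsets of $D$. The upper bound for $\ind Z$ then involves only a base of the extension, while the lower bound for $\Ind Z$ involves all elements of $\wp(D)$. The heart of the article is Theorem~\ref{thm: sensitive}. Roughly speaking, it provides a base such that every element of $\wp(D)$ separating two given closed sets is, somewhere, sensitive to $N$ members of the base at once.

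Several other ingredients are borrowed. Forcing a copy of $Y$ into a partition by attaching uncountably many auxiliary spaces goes back to \cite{Vop58}, and our attachments are variants of the Alexandroff double \cite{Eng68}. The failure of the finite sum theorem for inductive dimensions was discovered in \cite{Lok49}, and it also underlies Filippov's examples. Keeping first countability by distributing continuum many tasks over the points of a metrizable space is a familiar device in this subject (see \cite{Cha19} for first countable examples). Lemma~\ref{lem: Simon} on Boolean functions is due to Simon \cite{Sim83}.

We proceed in the following order. Section~2 collects the facts about dimension that we need. In Section~3 we recall de Vries extensions and define $N$-sensitive ones, and in Section~4 we prove that they exist. In Section~5 we use a de Vries extension to raise the large inductive dimension of a space by one. The main theorems are derived in Section~6.

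\section{Inductive dimensions}

By a \emph{compactum} we mean a compact Hausdorff space. A closed subset $L$ of a compactum $X$ is a \emph{partition} between disjoint closed sets $E_0,E_1$ if $X\setminus L$ is the union of disjoint open sets $O_0\supseteq E_0$ and $O_1\supseteq E_1$, which we call the \emph{sides} of $L$.

\begin{definition}
Set $\ind X=\Ind X=-1$ iff $X=\varnothing$, and let $n\ge0$.
\begin{enumerate}
\item $\ind_xX\le n$ if $x$ has arbitrarily small open neighborhoods whose boundaries have $\ind\le n-1$, and $\ind X\le n$ if this holds for all $x\in X$.
\item $\Ind X\le n$ if between any two disjoint closed subsets of $X$ there is a partition with $\Ind\le n-1$.
\end{enumerate}
If no $n$ works, the dimension is $\infty$.
\end{definition}

The following facts are standard (see \cite[Ch.~7]{Eng89} and \cite{Eng95}).

\begin{theorem}\label{thm: classical}
Let $X$ be a compactum.
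\begin{enumerate}
\item $\dim X\le\ind X\le\Ind X$. None of these increases on passing to a closed subspace, and on a finite topological sum each is the maximum of its values on the summands.
\item If $\dim X\le0$, then $\Ind X\le0$. If $\ind X\le1$, then $\Ind X\le1$.
\item If $X$ is a countable union of closed sets with $\dim\le n$, then $\dim X\le n$.
\item If $X$ is metrizable, then its three dimensions agree. The cube $[0,1]^n$ has dimension $n$, and the limit of an inverse sequence of finite graphs has dimension at most $1$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem: product}
If $Y$ and $S$ are compacta and $S$ is zero-dimensional, then $\ind(Y\times S)\le\ind Y$ and $\Ind(Y\times S)\le\Ind Y$.
\end{lemma}

\begin{proof}
Both proofs are by induction on the right side. For $\ind$, if $W\subseteq Y$ is open with boundary $L$ and $S'\subseteq S$ is clopen, then $W\times S'$ has boundary $L\times S'$. For $\Ind$, let $E_0,E_1\subseteq Y\times S$ be disjoint and closed. By compactness, $S$ splits into finitely many clopen sets $S_k$ such that $E_0\cap(Y\times S_k)$ and $E_1\cap(Y\times S_k)$ have disjoint projections to $Y$. Take a partition $L_k$ between these projections with $\Ind L_k<\Ind Y$. The topological sum of the sets $L_k\times S_k$ is a partition between $E_0$ and $E_1$.
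\end{proof}

\begin{definition}
Let $B$ be a compactum and let $\pi_\lambda:G_\lambda\to B$, $\lambda\in\Lambda$, be continuous maps from compacta. Let $Z$ be the disjoint union of $B$ and all the $G_\lambda$, and let $\pi:Z\to B$ be the identity on $B$ and $\pi_\lambda$ on $G_\lambda$. As basic open sets of $Z$ take the open subsets of the $G_\lambda$ and the sets
\[
\pi^{-1}(W)\setminus\bigcup\{G_\lambda\mid\lambda\in\Lambda_0\},
\]
where $W$ is open in $B$ and $\Lambda_0$ is finite. We say that $Z$ is obtained by \emph{attaching} the \emph{satellites} $G_\lambda$ to $B$.
\end{definition}

\begin{remark}\label{rem: attaching}
\begin{enumerate}
\item[]
\item $Z$ is a compactum. Indeed, let $G\cup\{\infty\}$ be the one-point compactification of the topological sum $G$ of the satellites. Then $Z$ is homeomorphic to the closed subspace $(B\times\{\infty\})\cup\{(\pi(g),g)\mid g\in G\}$ of $B\times(G\cup\{\infty\})$.
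\item The map $\pi$ is continuous and the satellites are clopen. Hence a closed subset of $Z$ that misses $B$ meets only finitely many satellites.
\item Let $B'\subseteq B$ and $G'_\lambda\subseteq G_\lambda$ be closed, with $\pi[G'_\lambda]\subseteq B'$. Then $B'\cup\bigcup_\lambda G'_\lambda$ is closed in $Z$, and it is the space obtained by attaching the $G'_\lambda$ to $B'$.
\item Suppose that $B$ and all $G_\lambda$ are first countable, and that each $x\in B$ lies in only countably many of the sets $\pi[G_\lambda]$. Then $Z$ is first countable, since a satellite with $x\notin\pi[G_\lambda]$ misses $\pi^{-1}(W)$ for all small neighborhoods $W$ of $x$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem: attaching}
Let $Z$ be obtained by attaching the $G_\lambda$ to $B$, and let $n\ge0$.
\begin{enumerate}
\item If each $\pi_\lambda$ is constant, and $B$ and all $G_\lambda$ have $\ind\le n$, then $\ind Z\le n$.
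\item If each $\pi_\lambda$ is constant, and $B$ and all $G_\lambda$ have $\Ind\le n$, then $\Ind Z\le n$.
\item If each $\pi_\lambda$ has countable image, and $B$ and all $G_\lambda$ have $\Ind\le n$, then $\Ind Z\le n+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Only points of $B$ need attention. Let $O$ be $\pi^{-1}(W)$ with finitely many satellites removed. Each satellite is contained in $O$ or misses $O$. So the boundary of $O$ lies in $B$, and hence in the boundary of $W$ in $B$.

(2) and (3). Let $E_0,E_1\subseteq Z$ be disjoint and closed. Choose open subsets $W_\varepsilon\supseteq E_\varepsilon\cap B$ of $B$ with disjoint closures. By Remark~\ref{rem: attaching}(2), there is a finite set $\Lambda_0$ such that $E_\varepsilon\cap G_\lambda\subseteq\pi^{-1}(W_\varepsilon)$ for $\lambda\notin\Lambda_0$ and $\varepsilon=0,1$. In case (2), enlarge $W_0,W_1$ to the sides of a partition $L$ of $B$ with $\Ind L\le n-1$. In case (3), keep them and put $L=B\setminus(W_0\cup W_1)$, so that $\Ind L\le n$.

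For $\lambda\notin\Lambda_0$, split $G_\lambda$ into disjoint clopen sets $O_{\lambda,0},O_{\lambda,1}$ with $\pi_\lambda^{-1}(W_\varepsilon)\subseteq O_{\lambda,\varepsilon}$. In case (2) this is possible because $\pi_\lambda$ is constant. In case (3) it is possible because the countable compactum $\pi[G_\lambda]$ is zero-dimensional and $W_0,W_1$ have disjoint closures. For $\lambda\in\Lambda_0$, let $O_{\lambda,0},O_{\lambda,1}$ be the sides of a partition $L_\lambda$ of $G_\lambda$ between $E_0\cap G_\lambda$ and $E_1\cap G_\lambda$ with $\Ind L_\lambda\le n-1$. The two sets $W_\varepsilon\cup\bigcup_\lambda O_{\lambda,\varepsilon}$ are open and disjoint, and they contain $E_0$ and $E_1$, respectively. The complement of their union is the topological sum of $L$ and the $L_\lambda$ for $\lambda\in\Lambda_0$.
\end{proof}

\section{De Vries extensions}

Let $\RO(M)$ be the complete Boolean algebra of regular open subsets of a compactum $M$, with the proximity given by $O\prec O'$ iff $\cl(O)\subseteq O'$ \cite{deV62}. The \emph{de Vries extension} of a compactification $e:D\to M$ is the map $e^{-1}:\RO(M)\to\wp(D)$. It is 1-1, its image is $\RO(D)$, and it determines the compactification up to isomorphism \cite[Lem.~4.1, Thms.~4.5 and 5.9]{BMO19}. We work with the following compactifications.

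\begin{definition}
Let $K$ be a nonempty metrizable compactum with $\dim K\le1$, let $D$ be a countable set, and let $r:D\to K$ be a map such that $r^{-1}(W)$ is infinite for each nonempty open $W\subseteq K$. The space $M=K\cup D$ obtained by attaching each singleton $\{d\}$ to $K$ at $r(d)$ is called a \emph{scaffold}.
\end{definition}

A scaffold is a second countable compactification of the discrete space $D$ with remainder $K$. An infinite set $S\subseteq D$ converges to $x\in K$ iff the family $(r(d))_{d\in S}$ does. Because $D$ is discrete, the de Vries extension $\RO(M)\to\wp(D)$ is a bijection. Its inverse is
\[
\zeta(U)=M\setminus\cl(D\setminus U).
\]
We transfer the proximity to $\wp(D)$, so $U\prec V$ iff $\cl(U)\subseteq\zeta(V)$. The boundary of $\zeta(U)$ is
\[
\partial U=\cl(U)\cap\cl(D\setminus U)\subseteq K.
\]

\begin{definition}
A family $\mathcal U\subseteq\wp(D)$ is a \emph{base} of the extension if whenever $V\subseteq D$ and $x\in K\cap\zeta(V)$, there is $U\in\mathcal U$ with $x\in\zeta(U)$ and $U\prec V$.
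\end{definition}

Equivalently, each neighborhood in $M$ of a point $x\in K$ contains $\cl(U)$ for some $U\in\mathcal U$ with $x\in\zeta(U)$.

\begin{lemma}\label{lem: thin base}
The de Vries extension of a scaffold has a countable base $\mathcal V$ such that $\ind\partial V\le0$ for each $V\in\mathcal V$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem: attaching}(1), $\ind M\le1$. As $M$ is second countable, its topology has a countable base of open sets $O$ whose boundaries have $\ind\le0$. For $V=O\cap D$ we have $O\subseteq\zeta(V)$ and $\cl(V)=\cl(O)$, so $\partial V\subseteq\cl(O)\setminus O$. These sets $V$ form the desired base.
\end{proof}

We will also need a base of a quite different kind. To describe it, we test the elements of $\wp(D)$ against convergent sets of atoms.

\begin{definition}
Let $M=K\cup D$ be a scaffold and let $N\ge1$.
\begin{enumerate}
\item An \emph{$N$-fan} is a tuple $(S_0,\dots,S_N)$ of pairwise disjoint infinite subsets of $D$, all converging to the same point of $K$, called its \emph{limit}. To \emph{shrink} a fan is to replace each $S_i$ by an infinite subset.
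\item A set $P\subseteq D$ \emph{cuts} the fan if one of $P$, $D\setminus P$ contains $S_0$ and the other contains $S_1\cup\dots\cup S_N$.
\item A set $U\subseteq D$ \emph{decides} $S\subseteq D$ if $S\cap U$ or $S\setminus U$ is finite. It \emph{respects} the fan if it decides $\bigcup\{S_i\mid 0\le i\le N,\ i\ne j\}$ for some $j\in\{1,\dots,N\}$.
\item Let $A_0,A_1$ be disjoint closed subsets of $K$. A set $\mathcal F$ of $N$-fans \emph{guards} $(A_0,A_1)$ if every $P\subseteq D$ with $A_1\subseteq\zeta(P)$ and $A_0\subseteq\zeta(D\setminus P)$ cuts a member of $\mathcal F$.
\end{enumerate}
\end{definition}

A set that cuts or respects a fan still does so after the fan is shrunk.

\begin{example}\label{ex: interval}
Let $M$ be a scaffold with $K=[0,1]$. Then the set of all $N$-fans guards $(\{0\},\{1\})$. To see this, suppose that $1\in\zeta(P)$ and $0\in\zeta(D\setminus P)$. Since $K$ is connected, there is $x\in\partial P$. Choose infinite subsets of $P$ and of $D\setminus P$ converging to $x$, and split the second into $N$ infinite sets.
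\end{example}

The next notion is the one that separates the two inductive dimensions.

\begin{definition}\label{def: sensitive}
The de Vries extension of a scaffold is \emph{$N$-sensitive} if there are a base $\mathcal U$ and disjoint closed sets $A_0,A_1\subseteq K$ such that the set of $N$-fans respected by all members of $\mathcal U$ guards $(A_0,A_1)$.
\end{definition}

\section{Sensitive de Vries extensions}

In this section we construct an $N$-sensitive extension for each $N\ge1$. We start with two lemmas on Boolean functions.

By a \emph{cube} we mean a subset of $\{0,1\}^I$ that is a product of nonempty sets. A coordinate is \emph{free} if its factor is $\{0,1\}$. Let $\tau^i$ be the result of changing the $i$-th coordinate of $\tau$. If $Q$ is a cube and $f:Q\to\{0,1\}$, then $i$ is \emph{sensitive} for $f$ at $\tau\in Q$ if $i$ is free and $f(\tau^i)\ne f(\tau)$. When $I$ is finite, $f$ is given by a unique multilinear polynomial over $\mathbb F_2$ in the free coordinates, and the \emph{degree} of $f$ is the degree of this polynomial. Restriction to a subcube does not increase the degree.

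\begin{lemma}[Simon \cite{Sim83}]\label{lem: Simon}
Let $f$ be a function on a finite cube with fewer than $N$ sensitive coordinates at each point. Then $f$ depends on at most $N4^N$ coordinates, and so has degree at most $N4^N$.
\end{lemma}

\begin{proof}
We recall the argument. Suppose $E$ is a nonempty subset of a finite cube and each point of $E$ has at least $t$ neighbors in $E$. Then $|E|\ge2^t$, as we see by induction on $t$ after splitting $E$ along a coordinate that is not constant on it.

Let the cube have $q$ free coordinates, and let $E_i$ be the set of points at which $i$ is sensitive. If $\tau\in E_i$ and a free coordinate $j$ is sensitive neither at $\tau$ nor at $\tau^i$, then $\tau^j\in E_i$. So every nonempty $E_i$ has at least $2^{q-2N}$ points. Since $\sum_i|E_i|\le N2^q$, at most $N4^N$ of the $E_i$ are nonempty.
\end{proof}

\begin{lemma}\label{lem: extension}
Let $Q$ be a finite cube with distinct free coordinates $u_1,\dots,u_m$, and possibly others. Let $Q^-$ be the union of the faces $\{u_s=1\}$, $1\le s\le m$. If $f:Q^-\to\{0,1\}$ has degree less than $m$ on each of these faces, then $f$ has exactly one extension to $Q$ of degree less than $m$.
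\end{lemma}

\begin{proof}
Use the variables $w_s=1+u_s$ in place of the $u_s$, which does not affect degrees. Restricting a multilinear polynomial to the $s$-th face deletes the monomials containing $w_s$ and keeps the others. Extend $f$ to $Q$ arbitrarily, and delete from its polynomial all monomials divisible by $w_1\cdots w_m$. These vanish on $Q^-$, so the result still extends $f$. Every remaining monomial is kept on some face, and so has degree less than $m$.

For uniqueness, suppose that $g$ has degree less than $m$ and vanishes on $Q^-$. Any monomial of $g$ would omit some $w_s$, and so would be kept on the $s$-th face. Hence $g=0$.
\end{proof}

For the rest of the section fix $N\ge1$ and put $m=N4^N+1$. Graphs are finite and simple, and are identified with their geometric realizations.

\begin{definition}
\begin{enumerate}
\item[]
\item A \emph{labeling} of a graph $\Gamma$ over a finite set $I$ assigns a cube $Q_v\subseteq\{0,1\}^I$ to each vertex $v$, and a cube $Q_e\subseteq Q_v\cap Q_w$ to each edge $e=vw$. For an interior point $x$ of $e$ we put $Q_x=Q_e$. The \emph{total space} is the compactum
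\[
T(\Gamma)=\{(x,\tau)\in\Gamma\times\{0,1\}^I\mid\tau\in Q_x\}.
\]
\item A \emph{section} is a family of functions $\varphi_v:Q_v\to\{0,1\}$ of degree less than $m$, one for each vertex, such that $\varphi_v$ and $\varphi_w$ agree on $Q_e$ for each edge $e=vw$.
\end{enumerate}
\end{definition}

A subdivision of a labeled graph is labeled by the same cubes $Q_x$. A section of the subdivision restricts to a section of the original graph, since all new vertices and edges inside $e$ carry the cube $Q_e$.

We now define connected graphs $\Gamma_k$ labeled over sets $I_k$, and continuous surjections $f_k:\Gamma_{k+1}\to\Gamma_k$. We fix a metric on each $\Gamma_k$ when it is defined. Let $\Gamma_0=[0,1]$ be a single edge and let $I_0=\varnothing$.

Suppose $\Gamma_k$ is given. For vertices $v,w$ of a subdivision of $\Gamma_k$, write $v\sim w$ if they are equal or adjacent, and let $\St(v)$ be the union of the closed edges having an endpoint $w\sim v$. Choose a subdivision $\Gamma'_k$ so fine that for all $j\le k$ the image of each $\St(v)$ in $\Gamma_j$ has diameter less than $2^{-k}$. The vertex set of $\Gamma_{k+1}$ is
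\[
J_k=\{(v,s)\mid v\text{ is a vertex of }\Gamma'_k,\ 1\le s\le m\},
\]
and distinct vertices $(v,s)$ and $(w,t)$ are adjacent iff $v\sim w$. Let $f_k$ be the simplicial map onto $\Gamma'_k$ given by $(v,s)\mapsto v$. Let $I_{k+1}$ be the disjoint union of $I_k$ and $J_k$. Define cubes in $\{0,1\}^{J_k}$ by
\[
R_v=\{u\mid u(w,t)=0\text{ whenever }w\not\sim v\},\qquad
R_{v,s}=\{u\in R_v\mid u(v,s)=1\}.
\]
We label a vertex $(v,s)$, and an edge $e$ joining $(v,s)$ to $(w,t)$, by
\[
Q_{(v,s)}=Q_v\times R_{v,s},\qquad Q_e=Q_{f_k[e]}\times(R_{v,s}\cap R_{w,t}).
\]
Here $f_k[e]$ is a vertex or an edge of $\Gamma'_k$, and the intersection is nonempty because $v\sim w$.

At every point of $\Gamma_{k+1}$ some new coordinate is forced to be $1$. The point of the next proof is that a section can nevertheless be evaluated with all new coordinates equal to $0$. We call a section of $\Gamma_k$ \emph{separating} if, for $\varepsilon=0,1$, it is the constant $\varepsilon$ at every vertex that is mapped to $\varepsilon\in\Gamma_0$.

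\begin{lemma}\label{lem: no section}
No $\Gamma_k$ has a separating section.
\end{lemma}

\begin{proof}
This is clear for $\Gamma_0$, all of whose cubes are the same singleton. We show that a separating section $\varphi$ of $\Gamma_{k+1}$ yields one of $\Gamma_k$.

For $u\in\{0,1\}^{J_k}$ and a vertex $v$ of $\Gamma'_k$, write $u_v=(u(v,1),\dots,u(v,m))$. If $s\ne t$, then $Q_{(v,s)}\cap Q_{(v,t)}$ is the label of the edge joining $(v,s)$ to $(v,t)$. So the functions $\varphi_{(v,1)},\dots,\varphi_{(v,m)}$ combine to a function on the part of $Q_v\times R_v$ where $u_v\ne0$. By Lemma~\ref{lem: extension}, it has a unique extension $\Phi_v$ to $Q_v\times R_v$ of degree less than $m$. Put
\[
\psi_v(\tau)=\Phi_v(\tau,0)\qquad(\tau\in Q_v).
\]
Then $\psi_v$ has degree less than $m$.

Let $e=vw$ be an edge of $\Gamma'_k$, and consider $g=\Phi_v-\Phi_w$ on the cube $Q_e\times(R_v\cap R_w)$. All coordinates of $u_v$ and $u_w$ are free in this cube, and $g$ has degree less than $m$. Since each $(v,s)$ is adjacent to each $(w,t)$, the function $g$ vanishes wherever both $u_v\ne0$ and $u_w\ne0$. Apply the uniqueness in Lemma~\ref{lem: extension} to the coordinates $u_v$, on each subcube where $u_w$ has a fixed nonzero value. It shows that $g$ vanishes wherever $u_w\ne0$. A second application, to the coordinates $u_w$, gives $g=0$. Therefore $\psi_v$ and $\psi_w$ agree on $Q_e$, and $\psi$ is a section of $\Gamma'_k$.

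If $v$ is mapped to $\varepsilon\in\{0,1\}$, then so is each $(v,s)$, and $\Phi_v$ is the constant $\varepsilon$ by uniqueness. Thus $\psi$ restricts to a separating section of $\Gamma_k$.
\end{proof}

\begin{notation}
Let $K$ be the inverse limit of the $\Gamma_k$, and write $x_k\in\Gamma_k$ for the coordinates of $x\in K$. Then $K$ is a metrizable compactum with $\dim K\le1$. Put $I=\bigcup_kI_k$ and
\begin{align*}
A_\varepsilon&=\{x\in K\mid x_0=\varepsilon\}\qquad(\varepsilon=0,1),\\
Q_x&=\{\tau\in\{0,1\}^I\mid\tau|_{I_k}\in Q_{x_k}\text{ for all }k\},\\
T&=\{(x,\tau)\in K\times\{0,1\}^I\mid\tau\in Q_x\}.
\end{align*}
\end{notation}

The space $T$ is the inverse limit of the $T(\Gamma_k)$, so it is a metrizable compactum. By construction, $Q_{x_{k+1}}$ is the product of $Q_{x_k}$ and a cube. Hence, for each $k$, the set $Q_x$ is the product of $Q_{x_k}$ and a cube. As the $f_k$ are onto, so are the projections $T\to K$ and $T\to T(\Gamma_k)$.

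\begin{proposition}\label{prop: T}
\begin{enumerate}
\item[]
\item For each $x\in K$ and each neighborhood $W$ of $x$ there is $i\in I$ such that $\tau(i)=1$ for all $\tau\in Q_x$, and $x'\in W$ whenever $(x',\tau')\in T$ and $\tau'(i)=1$.
\item Let $\varphi:T\to\{0,1\}$ be continuous, with $\varphi(x,\tau)=\varepsilon$ whenever $x\in A_\varepsilon$. Then there is $(x,\tau)\in T$ such that $\varphi(x,\cdot)$ has at least $N$ sensitive coordinates at $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1). Choose $j\le k$ so that $x'\in W$ whenever $x'_j$ is at distance less than $2^{-k}$ from $x_j$. Let $i=(v,s)\in J_k$ be a vertex of the smallest simplex of $\Gamma_{k+1}$ containing $x_{k+1}$. Then $Q_{x_{k+1}}\subseteq Q_{(v,s)}$, so $\tau(i)=1$ for all $\tau\in Q_x$. Suppose $(x',\tau')\in T$ and $\tau'(i)=1$. Let $(w,t)$ be a vertex of the smallest simplex containing $x'_{k+1}$. Then $\tau'|_{J_k}\in R_w$, so $w\sim v$, and hence $x'_k\in\St(v)$. Since also $x_k\in\St(v)$, the choice of $\Gamma'_k$ gives $x'\in W$.

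(2). By compactness, $\varphi$ factors through a continuous map $\varphi':T(\Gamma_k)\to\{0,1\}$ for some $k$. For each vertex $v$ of $\Gamma_k$ put $\varphi_v=\varphi'(v,\cdot)$. If $e=vw$ is an edge and $\tau\in Q_e$, then $\varphi'$ is constant on the connected set $e\times\{\tau\}$, so $\varphi_v(\tau)=\varphi_w(\tau)$. If $v$ is mapped to $\varepsilon\in\{0,1\}$, then $\varphi_v$ is the constant $\varepsilon$. By Lemma~\ref{lem: no section}, some $\varphi_v$ has degree at least $m>N4^N$. By Lemma~\ref{lem: Simon}, it has at least $N$ sensitive coordinates at some $\sigma\in Q_v$. Choose $x\in K$ with $x_k=v$ and extend $\sigma$ to $\tau\in Q_x$. Because $Q_x$ is the product of $Q_v$ and a cube, the same coordinates are sensitive for $\varphi(x,\cdot)$ at $\tau$.
\end{proof}

It remains to turn the coordinates $i\in I$ into sets of atoms.

\begin{theorem}\label{thm: sensitive}
For each $N\ge1$ there is a scaffold whose de Vries extension is $N$-sensitive.
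\end{theorem}

\begin{proof}
Choose a countable family $t_d=(r(d),\tau_d)$, $d\in D$, of points of $T$ such that each nonempty open subset of $T$ contains $t_d$ for infinitely many $d$. Since $T\to K$ is onto, $r$ defines a scaffold $M=K\cup D$. We extend $r$ to $M$ by the identity on $K$. For $i\in I$ put
\[
U_i=\{d\in D\mid\tau_d(i)=1\},
\]
and let $\mathcal U$ consist of the sets $U_i\setminus E$ with $i\in I$ and $E\subseteq D$ finite.

We first check that $\mathcal U$ is a base. A neighborhood of $x\in K$ in $M$ contains a closed set $r^{-1}(W)\setminus E$, where $W$ is a closed neighborhood of $x$ in $K$ and $E\subseteq D$ is finite. Take $i$ as in Proposition~\ref{prop: T}(1) and let $U=U_i\setminus E$. Then $\cl(U)\subseteq r^{-1}(W)\setminus E$. If $x\in\cl(D\setminus U)$, then an infinite subset of $D\setminus U_i$ converges to $x$. The corresponding points $t_d$ have a cluster point $(x,\tau)\in T$ with $\tau(i)=0$, contrary to the choice of $i$. So $x\in\zeta(U)$.

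Now let $P\subseteq D$ satisfy $A_1\subseteq\zeta(P)$ and $A_0\subseteq\zeta(D\setminus P)$. Write $P_1=P$ and $P_0=D\setminus P$. Say that an infinite set $S\subseteq D$ \emph{tends to} $t\in T$ if $(t_d)_{d\in S}$ converges to $t$. Let $\Sigma_\varepsilon$ be the set of points of $T$ to which some infinite subset of $P_\varepsilon$ tends. The sets $\Sigma_0,\Sigma_1$ are closed and cover $T$.

Suppose first that there is $(x,\tau)\in\Sigma_0\cap\Sigma_1$. Choose $S_0\subseteq P_0$ and pairwise disjoint $S_1,\dots,S_N\subseteq P_1$, all tending to $(x,\tau)$. They form an $N$-fan with limit $x$ that is cut by $P$. Each $U_i$ decides $S_0\cup\dots\cup S_N$, so each member of $\mathcal U$ respects this fan.

Suppose next that $\Sigma_0\cap\Sigma_1=\varnothing$. Then the characteristic function $\varphi$ of $\Sigma_1$ is continuous. If $x\in A_\varepsilon$, then $x\notin\cl(P_{1-\varepsilon})$, so $\varphi(x,\tau)=\varepsilon$ for all $\tau\in Q_x$. By Proposition~\ref{prop: T}(2), there are $\varepsilon\in\{0,1\}$, a point $(x,\tau)\in\Sigma_\varepsilon$, and distinct $i_1,\dots,i_N\in I$ with $(x,\tau^{i_j})\in\Sigma_{1-\varepsilon}$ for all $j$. Choose $S_0\subseteq P_\varepsilon$ tending to $(x,\tau)$, and $S_j\subseteq P_{1-\varepsilon}$ tending to $(x,\tau^{i_j})$. These points are distinct, so after finitely many deletions the sets are pairwise disjoint. They form an $N$-fan with limit $x$ that is cut by $P$. For any $i\in I$, at most one of the points $\tau^{i_j}$ differs from $\tau$ in the coordinate $i$. Therefore each member of $\mathcal U$ respects the fan.
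\end{proof}

\section{Raising the large inductive dimension}

We now pass from de Vries extensions to spaces. Let $\mathfrak c$ be the cardinality of the continuum and let $C=\{0,1\}^{\mathbb N}$ be the Cantor set.

\begin{definition}
A nonempty compactum is \emph{admissible} if it is first countable, has cardinality at most $\mathfrak c$, and is a finite union of closed subspaces with $\ind\le1$.
\end{definition}

By Theorem~\ref{thm: classical}, an admissible compactum has $\dim\le1$.

\begin{notation}
Throughout this section we fix the following.
\begin{itemize}
\item An admissible compactum $Y=Y_1\cup\dots\cup Y_N$, where each $Y_j$ is nonempty and closed and $\ind Y_j\le1$. We also write $Y_0=Y$.
\item A scaffold $M=K\cup D$, and a base $\mathcal V$ as in Lemma~\ref{lem: thin base}.
\item A set $\mathcal F$ of $N$-fans that is closed under shrinking.
\end{itemize}
\end{notation}

First we replace each point of $D$ by a copy of $Y$. Let $H=K\cup(Y\times D)$ be obtained by attaching each $Y\times\{d\}$ to $K$ by the constant map with value $r(d)$. Let $h:H\to M$ be the identity on $K$ and send $(y,d)$ to $d$. Then $h$ is continuous, and the preimages of the neighborhoods of $x\in K$ in $M$ form a neighborhood base at $x$ in $H$. Put $B=H\times C$. We write the points of $B$ as $(x,c)$ or $(y,d,c)$.

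Next we attach satellites to $B$. A \emph{code} is a family $(y_d,\varepsilon_d)_{d\in D}$ of locally constant maps $y_d:C\to Y$ and $\varepsilon_d:C\to\{0,1\}$. There are at most $\mathfrak c$ codes. Assign a code to each $c\in C$ in such a way that every code is assigned to uncountably many points of every nonempty open subset of $C$. To see that this can be done, call two points of $C$ equivalent if they differ in only finitely many even coordinates. There are $\mathfrak c$ classes, and each meets every nonempty open set in an uncountable set.

Let $(y_d,\varepsilon_d)_{d\in D}$ be the code assigned to $c$, and put
\[
P_c=\{d\in D\mid\varepsilon_d(c)=1\}.
\]
Call $c$ \emph{active} if $P_c$ cuts a member of $\mathcal F$. For active $c$, choose such a fan $(S^c_0,\dots,S^c_N)\in\mathcal F$, and let $x_c$ be its limit. Since $\mathcal V$ is countable, we may shrink the fan so that for each $i\in\{0,\dots,N\}$:
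\begin{enumerate}
\item[(S1)] every $V\in\mathcal V$ decides $S_i^c$;
\item[(S2)] there is $k(c,i)\in\{1,\dots,N\}$ with $y_d(c)\in Y_{k(c,i)}$ for all $d\in S_i^c$.
\end{enumerate}
Define a closed subspace of $Y\times M$ by
\[
G_c=\bigcup_{i=0}^N Y_i\times(S_i^c\cup\{x_c\}),
\]
and define $\pi_c:G_c\to B$ by
\[
\pi_c(y,d)=(y_d(c),d,c),\qquad\pi_c(y,x_c)=(x_c,c).
\]
The map $\pi_c$ depends only on the second coordinate and has countable image. It is continuous by the description of the neighborhoods of $x_c$ in $H$.

\begin{definition}\label{def: Z}
Let $Z$ be obtained by attaching to $B$ disjoint copies of the spaces $G_c$, for active $c$, by the maps $\pi_c$. Let $\pi:Z\to B$ be the resulting retraction, and let
\[
p=(h\times\mathrm{id}_C)\circ\pi:Z\to M\times C.
\]
\end{definition}

\begin{remark}\label{rem: points}
The points of $Z$ are of three kinds.
\begin{enumerate}
\item A point of a satellite has the clopen neighborhood $G_c$, which is a closed subspace of the product of $Y$ and a countable compactum.
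\item A point $(y,d,c)$ of $B$ has the clopen neighborhood $p^{-1}(\{d\}\times C)$. This is obtained by attaching copies of closed subsets of $Y$ to $Y\times\{d\}\times C$ by constant maps.
\item A point $(x,c)\in K\times C$ has a neighborhood base consisting of the sets $p^{-1}(W\times C')$ with finitely many satellites removed. Here $W$ is a neighborhood of $x$ in $M$, and $C'$ is a clopen neighborhood of $c$.
\end{enumerate}
\end{remark}

We begin with the lower bound, in which a partition of $Z$ is converted into an element of $\wp(D)$.

\begin{proposition}\label{prop: lower}
Suppose $\mathcal F$ guards $(A_0,A_1)$, and let $C'\subseteq C$ be nonempty and clopen. Then every partition $L$ of $Z$ between $A_0\times C'$ and $A_1\times C'$ contains a copy of $Y$.
\end{proposition}

\begin{proof}
Let $O_\varepsilon\supseteq A_\varepsilon\times C'$ be the sides of $L$. We may assume that $L$ contains none of the sets $Y\times\{d\}\times\{c\}$.

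\begin{claim}\label{claim: code}
There is a code $(y_d,\varepsilon_d)_{d\in D}$ such that $(y_d(c),d,c)\in O_{\varepsilon_d(c)}$ for all $d\in D$ and $c\in C$.
\end{claim}

\begin{proof}[Proof of the Claim]
Fix $d$. For each $c$ there are $y$ and $\varepsilon$ with $(y,d,c)\in O_\varepsilon$. As $O_\varepsilon$ is open, the same $y$ and $\varepsilon$ work on a clopen neighborhood of $c$. Cover $C$ by finitely many of these neighborhoods and make them disjoint.
\end{proof}

Fix such a code. For $d\in D$ and $\varepsilon\in\{0,1\}$, the set
\[
E_{d,\varepsilon}=\{(y_d(c),d,c)\mid c\in C,\ \varepsilon_d(c)=\varepsilon\}
\]
is a compact subset of $B\cap O_\varepsilon$. So $\pi^{-1}(E_{d,\varepsilon})\setminus O_\varepsilon$ is closed and misses $B$, and therefore meets only finitely many satellites. Since $D$ is countable, only countably many satellites meet any of these sets. Choose $c\in C'$ to which our code is assigned and which is not the index of one of those satellites.

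Let $x\in A_\varepsilon$. Since $(x,c)\in O_\varepsilon$, there is a neighborhood $W$ of $x$ in $M$ with $h^{-1}(W)\times\{c\}\subseteq O_\varepsilon$. By Claim~\ref{claim: code}, $\varepsilon_d(c)=\varepsilon$ for all $d\in W\cap D$. This shows that $A_1\subseteq\zeta(P_c)$ and $A_0\subseteq\zeta(D\setminus P_c)$. As $\mathcal F$ guards $(A_0,A_1)$, the point $c$ is active.

By the choice of $c$, every point $(y,d)\in G_c$ with $d\in D$ lies in $O_{\varepsilon_d(c)}$. Let $y\in Y$, and pick $j\ge1$ with $y\in Y_j$. The subsets $\{y\}\times S_0^c$ and $\{y\}\times S_j^c$ of $G_c$ both converge to $(y,x_c)$. They lie on different sides of $L$, because $P_c$ cuts the fan. So $(y,x_c)\in\cl(O_0)\cap\cl(O_1)\subseteq L$. Thus $L$ contains the subspace $Y\times\{x_c\}$ of $G_c$.
\end{proof}

For the upper bounds we go in the other direction, from elements of $\wp(D)$ to open sets. If $X$ is a closed subspace of $Z$ and $U\subseteq D$, put
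\[
X_U=X\cap p^{-1}(U\times C),\qquad \partial_XU=\cl(X_U)\cap\cl(X_{D\setminus U}).
\]
Since $p$ is continuous, $\partial_XU\subseteq p^{-1}(\partial U\times C)$. Consequently,
\begin{equation}\label{eq: boundary}
B\cap\partial_XU\subseteq\partial U\times C\quad\text{and}\quad G_c\cap\partial_XU\subseteq Y\times\{x_c\}.
\end{equation}

\begin{lemma}\label{lem: local}
Let $X$ be a closed subspace of $Z$ in which $X_D$ is dense. Let $\mathcal U$ be a base of the de Vries extension of $M$ with $\ind\partial_XU\le n-1$ for all $U\in\mathcal U$. Then $\ind_zX\le n$ for each $z\in X\cap(K\times C)$.
\end{lemma}

\begin{proof}
Let $z=(x,c)$. By Remark~\ref{rem: points}(3), any neighborhood of $z$ contains a set $p^{-1}(W\times C)\cap Z'$, where $W$ is a neighborhood of $x$ in $M$ and $Z'$ is a clopen neighborhood of $z$. Choose $U\in\mathcal U$ with $x\in\zeta(U)$ and $\cl(U)\subseteq W$, and let $O=X\setminus\cl(X_{D\setminus U})$. Then $O$ is open in $X$, and it contains $z$ because $x\notin\cl(D\setminus U)$. Since $X_D$ is dense in $X$,
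\[
O\subseteq\cl(X_U)\subseteq p^{-1}(W\times C).
\]
So $O\cap Z'$ lies in the given neighborhood, and its boundary in $X$ is contained in $\partial_XU$.
\end{proof}

\begin{proposition}\label{prop: admissible}
The space $Z$ is admissible. If $1\le\Ind Y<\infty$, then $\Ind Z\le\Ind Y+1$.
\end{proposition}

\begin{proof}
Clearly $|Z|\le\mathfrak c$. As $D$ is countable, $H$ is first countable by Remark~\ref{rem: attaching}(4), and hence so is $B$. The satellites $G_c$ are first countable, and the sets $\pi[G_c]\subseteq H\times\{c\}$ are pairwise disjoint. By the same remark, $Z$ is first countable.

For $0\le i\le N$ and $1\le j,k\le N$, let $Z_{ijk}$ be the union of the closed subset $(K\cup(Y_k\times D))\times C$ of $B$ and the sets
\[
(Y_i\cap Y_j)\times(S_i^c\cup\{x_c\})\subseteq G_c,
\]
taken over all active $c$ with $k(c,i)=k$. The finitely many sets $Z_{ijk}$ cover $Z$. They are closed by (S2) and Remark~\ref{rem: attaching}(3).

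Let $X=Z_{ijk}$. We show that $\ind X\le1$ by considering the three kinds of points in Remark~\ref{rem: points}. By Lemma~\ref{lem: product}, $\ind(X\cap G_c)\le1$. The set $X\cap p^{-1}(\{d\}\times C)$ is obtained by attaching copies of $Y_i\cap Y_j$ to $Y_k\times\{d\}\times C$ by constant maps. So it has $\ind\le1$ by Lemmas~\ref{lem: product} and~\ref{lem: attaching}(1).

For the points of $K\times C$ we use Lemma~\ref{lem: local} with the base $\mathcal V$. The set $X_D$ is dense in $X$, since $Y_k\ne\varnothing$, $D$ is dense in $M$, and $S_i^c$ converges to $x_c$. Let $V\in\mathcal V$ and let $c$ be active. By (S1), one of $X_V\cap G_c$ and $X_{D\setminus V}\cap G_c$ involves only finitely many $d\in D$, so its closure misses $Y\times\{x_c\}$. As $G_c$ is clopen, (\ref{eq: boundary}) gives $G_c\cap\partial_XV=\varnothing$. Thus $\partial_XV\subseteq\partial V\times C$, which has $\ind\le0$. Hence $\ind X\le1$, and $Z$ is admissible.

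Finally, let $\Ind Y=n\ge1$. By Lemma~\ref{lem: attaching}(2), $\Ind H\le n$. By Lemma~\ref{lem: product}, $B$ and all $G_c$ have $\Ind\le n$. So $\Ind Z\le n+1$ by Lemma~\ref{lem: attaching}(3).
\end{proof}

\begin{proposition}\label{prop: upper}
Suppose that $\ind Y\le2$, and that the de Vries extension of $M$ has a base $\mathcal U$ each member of which respects every fan in $\mathcal F$. Then $\ind Z\le2$.
\end{proposition}

\begin{proof}
The clopen sets in Remark~\ref{rem: points}(1) and (2) have $\ind\le2$ by Lemmas~\ref{lem: product} and~\ref{lem: attaching}(1). The set $Z_D$ is dense in $Z$. So, by Lemma~\ref{lem: local}, it is enough to prove that $\ind\partial_ZU\le1$ for each $U\in\mathcal U$.

Let $c$ be active. There is $j(c)\in\{1,\dots,N\}$ such that $U$ decides the set $S=\bigcup\{S_i^c\mid i\ne j(c)\}$. Let $E$ be whichever of $S\cap U$ and $S\setminus U$ is finite. The set
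\[
G_c\cap\big((Y\setminus Y_{j(c)})\times(M\setminus E)\big)
\]
is open in $Z$, and the second coordinate of each of its points lies in $(S\setminus E)\cup\{x_c\}$. Therefore it misses $Z_U$ or $Z_{D\setminus U}$, and hence it misses $\partial_ZU$. Together with (\ref{eq: boundary}), this shows that $G_c\cap\partial_ZU\subseteq Y_{j(c)}\times\{x_c\}$.

It follows that $\partial_ZU$ is contained in the union of $K\times C$ and the sets $Y_{j(c)}\times\{x_c\}\subseteq G_c$. By Remark~\ref{rem: attaching}(3), this union is obtained by attaching spaces with $\ind\le1$ to $K\times C$ by constant maps. So it has $\ind\le1$ by Lemmas~\ref{lem: product} and~\ref{lem: attaching}(1).
\end{proof}

\section{The dimensions of compact Hausdorff spaces}

We iterate the construction of Section~5 in two ways. Sensitive extensions raise $\Ind$ while keeping $\ind\le2$, and the extension of Example~\ref{ex: interval} raises both.

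\begin{theorem}\label{thm: gap}
For each $n$ with $2\le n\le\infty$ there is a first countable compactum $X_n$ with $\dim X_n=1$, $\ind X_n=2$, and $\Ind X_n=n$.
\end{theorem}

\begin{proof}
For finite $n\ge1$ we construct admissible compacta $X_n$ with $\ind X_n\le2$ and $\Ind X_n=n$. Let $X_1=[0,1]$. Given $X_n$, write $Y=X_n$ as a union of $N$ nonempty closed sets with $\ind\le1$. By Theorem~\ref{thm: sensitive}, there is a scaffold with an $N$-sensitive de Vries extension. Let $\mathcal U,A_0,A_1$ be as in Definition~\ref{def: sensitive}, and let $\mathcal F$ be the set of $N$-fans respected by all members of $\mathcal U$. Then $\mathcal F$ is closed under shrinking and guards $(A_0,A_1)$.

Let $X_{n+1}$ be the space $Z$ of Definition~\ref{def: Z}. By Proposition~\ref{prop: admissible}, it is admissible and $\Ind X_{n+1}\le n+1$. By Proposition~\ref{prop: upper}, $\ind X_{n+1}\le2$. By Proposition~\ref{prop: lower}, every partition between $A_0\times C$ and $A_1\times C$ contains a copy of $X_n$, so $\Ind X_{n+1}\ge n+1$. This completes the induction.

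Let $X_\infty$ be obtained by attaching all the $X_n$ to a one-point space. It is first countable by Remark~\ref{rem: attaching}(4), and $\ind X_\infty\le2$ by Lemma~\ref{lem: attaching}(1). By Theorem~\ref{thm: classical}(1) and (3), $\Ind X_\infty=\infty$ and $\dim X_\infty\le1$.

Thus $\dim X_n\le1$, $\ind X_n\le2$, and $\Ind X_n=n$ for $2\le n\le\infty$. By Theorem~\ref{thm: classical}(2), both inequalities are equalities.
\end{proof}

Spaces with $\dim=1$ and large $\ind$ have been known since \cite{Vop58}. We need first countable ones for which $\Ind$ is also known exactly, and our construction supplies them.

\begin{proposition}\label{prop: equal}
For each $m$ with $1\le m\le\infty$ there is a first countable compactum $X'_m$ with $\dim X'_m=1$ and $\ind X'_m=\Ind X'_m=m$. For finite $m$ it can be chosen admissible.
\end{proposition}

\begin{proof}
Let $X'_1=[0,1]$. Given an admissible $X'_m$, let $X'_{m+1}$ be the space $Z$ built from $Y=X'_m$, a scaffold with $K=[0,1]$, and the set $\mathcal F$ of all $N$-fans. By Proposition~\ref{prop: admissible}, it is admissible and $\Ind X'_{m+1}\le m+1$.

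Fix $c\in C$, and let $O$ be an open neighborhood of $(1,c)$ whose closure misses $\{0\}\times C$. For a small clopen neighborhood $C'$ of $c$, the boundary of $O$ is a partition between $\{0\}\times C'$ and $\{1\}\times C'$. By Example~\ref{ex: interval} and Proposition~\ref{prop: lower}, it contains a copy of $X'_m$. Hence $\ind X'_{m+1}\ge m+1$, and both inductive dimensions equal $m+1$.

Let $X'_\infty$ be obtained by attaching all the $X'_m$ to a one-point space. It is first countable, and both of its inductive dimensions are infinite. In every case $\dim X'_m=1$ by Theorem~\ref{thm: classical}.
\end{proof}

We can now list all possible values of the three dimensions.

\begin{theorem}\label{thm: triples}
For $l,m,n\in\{0,1,2,\dots,\infty\}$, the following are equivalent.
\begin{enumerate}
\item There is a compact Hausdorff space $X$ with $\dim X=l$, $\ind X=m$, and $\Ind X=n$.
\item There is a first countable compact Hausdorff space with these dimensions.
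\item Either $l=m=n\le1$, or else $1\le l\le m\le n$ and $m\ge2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(2)$\Rightarrow$(1). This is trivial.

(1)$\Rightarrow$(3). Apply Theorem~\ref{thm: classical}(1) and (2).

(3)$\Rightarrow$(2). If $l=m=n\le1$, take a point or an interval. Otherwise let $X$ be the topological sum of $[0,1]^l$, $X'_m$, and $X_n$, where $[0,1]^\infty$ is the Hilbert cube. Then $X$ is a first countable compactum. By Theorem~\ref{thm: gap} and Proposition~\ref{prop: equal},
\begin{align*}
\dim X&=\max\{l,1,1\}=l,\\
\ind X&=\max\{l,m,2\}=m,\\
\Ind X&=\max\{l,m,n\}=n.\qedhere
\end{align*}
\end{proof}

\end{document}
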